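\documentclass[11pt,a4paper,oneside,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{propx}[thmx]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
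\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\title[Divisible affine domains in higher rank]{On divisible affine domains with reductive holonomy of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^d$ be a domain divisible by a discrete subgroup $\Gamma$ of $\SL_d(\R)\ltimes\R^d$, and let $H$ be the identity component of the Zariski closure of the linear part of $\Gamma$. We prove that $\Omega=\R^d$ when $H$ is a complex reductive group, and when $H$ is a simple group outside three split families, in any rank and any representation. For $H=\SL_d(\R)$ the same holds unless some eigenvalue is positive on every loxodromic element. These are cases of the Kleinian Markus conjecture.
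\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An affine manifold is a manifold with charts in $\R^d$ whose transition maps are affine. Markus asked whether a closed affine manifold carrying a parallel volume form must be complete. This paper concerns the Kleinian form of his question.

A \emph{domain} is a nonempty connected open subset of $\R^d$. A discrete subgroup $\Gamma$ of $\Aff(\R^d)$ \emph{divides} a domain $\Omega$ if it preserves $\Omega$ and the action on $\Omega$ is free, properly discontinuous and cocompact. The \emph{Kleinian Markus conjecture} predicts that $\R^d$ is the only domain divided by a subgroup of $\SL_d(\R)\ltimes\R^d$.

We write $L(\gamma)$ for the linear part of an affine map $\gamma$. Throughout, $H$ is the identity component, in the Lie group topology, of the real Zariski closure of $L(\Gamma)$. It is reductive exactly when $L(\Gamma)$ acts completely reducibly on $\R^d$.

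\subsection{State of the art}

Without the Kleinian hypothesis, completeness holds for nilpotent holonomy, by Fried, Goldman and Hirsch \cite{FGH}. It also holds for linear holonomy of discompacity one, by Carri\`ere \cite{Car}, which covers flat Lorentzian manifolds.

More is known for divisible domains. Tholozan \cite{Tho} treated $\mathrm U(n,1)$ and $\SO(3,\C)$, and Jo and Kim \cite{JK} treated convex domains of dimension at most five. Diaf, Galiay and Hanounah proved the conjecture in signature $(2,2)$ \cite{DGH1}. In \cite{DGH2}, which is the starting point of this paper, they proved it for virtually solvable groups and for linear holonomy in a semisimple group of real rank one.

The geometric arguments of \cite{Tho,DGH1,DGH2} rest on one mechanism. Each point of $\partial\Omega$ lies on a piece of an affine subspace contained in $\partial\Omega$, and such pieces cannot cross. In rank one these subspaces have dimension at least $d/2$, and two of them are either parallel or transverse. In higher rank this dichotomy fails. Moreover, the subspaces may be very small. For $H=\SL_n(\C)$ acting on $\C^n$, they may be complex lines, and two lines in general position do not meet once $n\geq3$.

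\subsection{Main results}

In Theorems \ref{thm:simple} to \ref{thm:general}, $\Omega\subset\R^d$ is a domain divided by a subgroup $\Gamma\leq\SL_d(\R)\ltimes\R^d$. Our first result places no restriction on the rank or on the representation.

\begin{thmx}\label{thm:simple}
Assume that $H$ is semisimple with at most one noncompact simple factor, and that this factor is not locally isomorphic to one of the split groups
\[
\SL_n(\R)\ \ (n\geq3),\qquad \SO(n,n)\ \ (n\geq5\text{ odd}),\qquad E_{6(6)}.
\]
Then $\Omega=\R^d$.
\end{thmx}

Thus the conjecture holds whenever $H$ is a non-split simple group, such as $\SL_n(\C)$, $\SL_n(\HH)$, $\SU(p,q)$ or $\SO_0(p,q)$ with $|p-q|\geq2$. It also holds for the split simple groups other than those listed. For complex groups we can allow several factors and a center.

\begin{thmx}\label{thm:complex}
Assume that $\R^d=\C^n$ and that $H$ is a complex reductive subgroup of $\GL_n(\C)$. Then $\Omega=\C^n$.
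\end{thmx}

For Zariski dense linear holonomy, the only remaining obstruction is a sign. An element of $\SL_d(\R)$ is \emph{loxodromic} if its eigenvalues have distinct moduli. They are then real, and we list them by decreasing modulus.

\begin{thmx}\label{thm:dense}
Assume that $H=\SL_d(\R)$, and that for each $j\in\{2,\dots,d-1\}$ some loxodromic element of $L(\Gamma)$ has negative $j$-th eigenvalue. Then $\Omega=\R^d$.
\end{thmx}

All three theorems come from one statement about reductive groups. Suppose that $H$ is reductive and that $L(\Gamma)\leq H$, which can be arranged by passing to a subgroup of finite index. Fix a Cartan decomposition $\fh=\fk\oplus\fp$, a maximal abelian subspace $\fa\subset\fp$, and a system of positive restricted roots. Let $K$ be the maximal compact subgroup with Lie algebra $\fk$, and let $M=Z_K(\fa)$. Equip $\R^d$ with a $K$-invariant scalar product for which $\fp$ acts by symmetric matrices. Let $w_0$ be the longest element of the restricted Weyl group, and let $\iota=-w_0$ be the opposition involution of $\fa$.

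An element of $\Gamma$ is \emph{loxodromic} if its linear part is conjugate in $H$ to $me^b$, where $m\in M$ and every positive root is positive on $b\in\fa$. We call $m$ an \emph{elliptic part} of the element.

\begin{defi}\label{def:positive}
A nonzero vector $v\in\R^d$ is a \emph{positive vector} for $\Gamma$ if:
\begin{enumerate}
\item $v$ is an eigenvector of $\fa$, and its weight $\chi$ satisfies $\chi\circ\iota\neq\chi$;
\item $M$ preserves the line $\R v$, and the elliptic parts of all loxodromic elements of $\Gamma$ fix $v$;
\item $v$ is orthogonal to every translation in $\Gamma$.
\end{enumerate}
\end{defi}

A positive vector has nonzero weight and is fixed by the identity component $M^\circ$.

\begin{thmx}\label{thm:general}
Assume that $H$ is reductive and that $L(\Gamma)\leq H$. If $\Gamma$ has no positive vector, then $\Omega=\R^d$.
\end{thmx}

These results fall short of the full conjecture. They do not cover non-reductive $H$, nor, in general, groups that have a positive vector. In particular, the Zariski dense case stays open when one of the eigenvalues in Theorem \ref{thm:dense} is always positive. Note also that our hypotheses concern the Zariski closure itself, and not a group containing it.

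\subsection{Outline of the proof}

We call affine subspaces \emph{flats}. The direction of a flat $F$ is written $\vec F$, and two flats of $\R^d$ are \emph{transverse} if their directions span $\R^d$. Transverse flats always meet.

Suppose that the graphs of pairwise distinct elements $\gamma_n\in\Gamma$ converge to a $d$-dimensional flat $R\subset\R^d\times\R^d$. We call the projection of $R$ to the second factor a \emph{limit flat} of $\Gamma$. The first step needs no hypothesis on the holonomy.

\begin{propx}\label{prop:boundary}
Let $\Gamma\leq\Aff(\R^d)$ divide a domain $\Omega\neq\R^d$. Then there is a limit flat $F\subset\partial\Omega$ such that no flat contained in $\R^d\setminus\Omega$ is transverse to $F$.
\end{propx}

That boundary flats cannot be crossed is the idea of \cite{Car,Tho,DGH1,DGH2}. In those papers, assumptions on the holonomy are used to extend a small piece of flat to a whole one. Here we choose a flat of minimal dimension instead.

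The second step handles the case where $F$ is too small to meet its own translates. It uses neither discreteness nor cocompactness.

\begin{propx}\label{prop:enlarge}
Let $H$ be reductive, let $\Gamma$ be a Zariski dense subgroup of $H\ltimes\R^d$ without positive vector, and let $\Lambda\subset\R^d$ be a closed $\Gamma$-invariant set. If $\Lambda$ contains a limit flat $F$, then it contains a flat transverse to $F$.
\end{propx}

The transverse flat is built from $F$ one weight space at a time. Benoist's limit cone \cite{Ben97} is convex and invariant under $\iota$. We follow a segment in this cone from the type of $F$ to the opposite type. At each weight hyperplane that the segment crosses, there are elements $\gamma_1$ and $\gamma_2$ which respectively contract and expand the corresponding weight space. Words $\gamma_1^ng'\gamma_2^mg$ with balanced exponents then move our flat parallel to itself, and the resulting copies sweep out a convex cone in the weight space. Either this cone is the whole weight space, or its dual contains a positive vector.

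Balanced words of this kind go back to Margulis' opposite sign lemma \cite{Mar} and to Abels, Margulis and Soifer \cite{AMS02}. Filling a missing direction by weak contractions and expansions is reminiscent of the blenders of Bonatti and D\'iaz \cite{BD}. Signs and elliptic parts of loxodromic elements are studied in \cite{Ben00,GR}.

\subsection{Organization of the paper}

Section \ref{sec:boundary} proves Proposition \ref{prop:boundary}, and Section \ref{sec:enlarge} proves Proposition \ref{prop:enlarge}. The theorems are deduced in Section \ref{sec:theorems}. From now on, $V=\R^d$.

\section{A flat in the boundary}\label{sec:boundary}

\subsection{Limits of graphs}

We will use twice that transverse intersections are stable.

\begin{lemma}\label{lem:transverse}
Let $R_n\to R$ be a convergent sequence of flats in an affine space $E$, and let $S$ be a flat with $\vec R+\vec S=\vec E$. Then every point of $R\cap S$ is a limit of points of $R_n\cap S$.
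\end{lemma}

\begin{proof}
Let $z\in R\cap S$. Choose a flat $R'\subset R$ through $z$ with $\vec{R'}\oplus\vec S=\vec E$, and flats $R_n'\subset R_n$ converging to $R'$. For large $n$, the set $R_n'\cap S$ is a single point, and this point tends to $z$.
\end{proof}

Let $\Gamma$ and $\Omega$ be as in Proposition \ref{prop:boundary}. For $\gamma\in\Gamma$, put $\gr(\gamma)=\{(x,\gamma x):x\in V\}$. Let $\cR$ be the set of accumulation points of $\{\gr(\gamma):\gamma\in\Gamma\}$ in the space of $d$-dimensional flats of $V\times V$. The set $\cR$ is closed. It is stable under the operations
\[
R\longmapsto R\gamma=\{(x,y):(\gamma x,y)\in R\},\qquad\gamma\in\Gamma.
\]
For $R\in\cR$, let $F(R)$ be the projection of $R$ to the second factor, and set
\[
R(\Omega)=\{y\in V:(x,y)\in R\text{ for some }x\in\Omega\}.
\]
This is an open subset of $F(R)$.

\begin{lemma}\label{lem:relations}
We have $R(\Omega)\subset\partial\Omega$ for every $R\in\cR$, and $R(\Omega)\neq\varnothing$ for some $R\in\cR$.
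\end{lemma}

\begin{proof}
Let $(x,y)\in R$ with $x\in\Omega$. There are distinct $\gamma_n\in\Gamma$ and points $x_n\to x$ with $\gamma_nx_n\to y$. Hence $y\in\overline\Omega$, and $y\notin\Omega$ because the action on $\Omega$ is proper.

Next, write $\Omega=\Gamma\mathcal C$ with $\mathcal C\subset\Omega$ compact, and pick $y\in\partial\Omega$. There are $\gamma_n\in\Gamma$ and $c_n\in\mathcal C$ with $\gamma_nc_n\to y$. Each $\gamma\mathcal C$ is a compact subset of $\Omega$, so we may take the $\gamma_n$ distinct. The flats meeting a given compact set form a compact family. After extraction, $\gr(\gamma_n)$ therefore converges to some $R\in\cR$, and $R$ contains a point $(c,y)$ with $c\in\mathcal C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:boundary}}

Among the $R\in\cR$ with $R(\Omega)\neq\varnothing$, choose one for which $F=F(R)$ has the smallest dimension.

We claim that $R(\Omega)=F$. Since $R(\Omega)$ is nonempty and open in $F$, it suffices to show that it is closed. Let $(x_j,y_j)\in R$ with $x_j\in\Omega$ and $y_j\to y$. Write $x_j=g_jc_j$ with $g_j\in\Gamma$ and $c_j\in\mathcal C$. The flat $Rg_j\in\cR$ contains $(c_j,y_j)$ and lies in $V\times F$. After extraction, $c_j\to c\in\mathcal C$ and $Rg_j\to R'\in\cR$, with
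\[
(c,y)\in R'\subset V\times F.
\]
So $R'(\Omega)\neq\varnothing$ and $F(R')\subset F$. By minimality, $F(R')=F$. This means that $R'$ is transverse to $V\times\{y\}$ inside $V\times F$. By Lemma \ref{lem:transverse}, there are points $c_j'\to c$ with $(c_j',y)\in Rg_j$. For large $j$ we have $g_jc_j'\in\Omega$ and $(g_jc_j',y)\in R$. Thus $y\in R(\Omega)$, and the claim is proved. By Lemma \ref{lem:relations}, $F\subset\partial\Omega$.

Now let $F'$ be a flat transverse to $F$, and let $y\in F\cap F'$. By the claim, $(x,y)\in R$ for some $x\in\Omega$. The flats $R$ and $V\times F'$ are transverse in $V\times V$. Writing $R=\lim\gr(\gamma_n)$, Lemma \ref{lem:transverse} gives points $x_n\to x$ with $\gamma_nx_n\in F'$. For large $n$, the point $\gamma_nx_n$ lies in $\Omega$. Hence $F'$ meets $\Omega$.\qed

\section{Enlarging flats}\label{sec:enlarge}

\subsection{The limit cone and the weights}

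In this section $H$ is the identity component of a reductive real algebraic subgroup of $\GL(V)$, and $G=H\ltimes V$. The subgroup $\Gamma\leq G$ is Zariski dense, and $\Lambda\subset V$ is closed and $\Gamma$-invariant. We denote by $T_w$ the translation by $w\in V$.

We keep the notation $K$, $M$, $\fa$, $\iota$ of the introduction. Let $A=\exp\fa$, let $N$ and $N^-$ be the unipotent groups of the positive and negative roots, and let $P=MAN$. The big cell $N^-P$ is Zariski open in $H$, and the two factors of an element of the big cell are regular functions of that element.

Write $\fa=\fa_s\oplus\fz$, where $\fa_s=\fa\cap[\fh,\fh]$ and $\fz$ is central. Let $\mu(g)$ and $\lambda(g)$ be the Cartan and Jordan projections of $L(g)$, for $g\in G$. Their $\fz$-components agree and define a homomorphism $\zeta:G\to\fz$. Set
\[
\fb=\fa_s\oplus\operatorname{span}\zeta(\Gamma).
\]
This subspace is stable under $w_0$ and contains $\mu(\Gamma)$ and $\lambda(\Gamma)$. The \emph{limit cone} $\cL\subset\fb$ is the closure of the union of the rays $\R_{\geq0}\lambda(\gamma)$, for $\gamma\in\Gamma$ loxodromic.

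\begin{fact}[\cite{Ben97,AMS95}]\label{fact:cone}
The cone $\cL$ is convex and $\iota$-invariant, and it has nonempty interior in $\fb$. The set $\mu(\Gamma)$ lies within bounded distance of $\cL$.
\end{fact}

This is often stated only for semisimple $H$; see also \cite[Chapter 6]{BQ}. The reductive case follows from the same two estimates, because $\zeta$ is additive. First, if $\gamma$ and $\delta$ are loxodromic and in general position, then $\gamma^m\delta^n$ is loxodromic for large $m,n$, and
\[
\lambda(\gamma^m\delta^n)=m\lambda(\gamma)+n\lambda(\delta)+O(1).
\]
General position can be achieved by conjugating $\delta$ in $\Gamma$, so $\cL$ is convex. Second, there is a finite set $S\subset\Gamma$ such that, for each $\gamma\in\Gamma$, some $s\gamma$ with $s\in S$ is loxodromic and satisfies $\lambda(s\gamma)=\mu(\gamma)+O(1)$. This gives the last assertion, and hence $\lambda(\Gamma)\subset\cL$. The span of $\cL$ contains $\fa_s$, by the semisimple case applied to $[\Gamma,\Gamma]$, so it equals $\fb$.

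For the rest of the section, \emph{weights} are those of $\fb$ on $V$. The weight spaces $V_\chi$ are mutually orthogonal and $MA$-invariant. For a set $\Phi$ of weights, write $V_\Phi=\bigoplus_{\chi\in\Phi}V_\chi$, and let $\Phi^c$ be the set of the other weights.

We call $\Phi$ \emph{saturated} if it contains every weight of the form $\chi+\alpha$ with $\chi\in\Phi$ and $\alpha$ a positive root. In that case $P$ preserves $V_\Phi$ and $N^-$ preserves $V_{\Phi^c}$. A \emph{$\Phi$-flat} is a flat of the form $gV_\Phi$ with $g\in G$.

\subsection{Closed sets invariant under similarities}

Let $Y=Y_0\oplus\dots\oplus Y_r$ be an orthogonal sum of nonzero Euclidean spaces, and let $1=c_0<c_1<\dots<c_r$. Let $\cS$ be the group of linear maps of the form $\bigoplus_ie^{c_it}O_i$, with $t\in\R$ and $O_i\in\mathrm O(Y_i)$. For $q\in Y$, we write $q_0$ for its component in $Y_0$.

\begin{lemma}\label{lem:similarity}
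Let $D\in\cS$ be a contraction, and let $Z\subset Y$ be a closed set with $DZ=Z$. Let $\mathcal E$ be a set of pairs $(S,q)\in\cS\times Y$ satisfying $S(Z+q)\subset Z$, and assume that the corresponding vectors $q_0$ span $Y_0$. Then either $Z+Y_0=Z$, or there is a nonzero $v\in Y_0$ such that
\[
Sv\in\R_{>0}v\quad\text{and}\quad\langle v,q\rangle\geq0\qquad\text{for all }(S,q)\in\mathcal E.
\]
\end{lemma}

\begin{proof}
The set $\cS_Z=\{S\in\cS:SZ\subset Z\}$ is a closed semigroup containing $D^{\pm1}$. We first check that it is a group. The group $\cS$ is the product of $\R$ and a compact group, so it has a bi-invariant metric. Given $S\in\cS_Z$, choose integers $l_k$ such that the sequence $(S^kD^{l_k})_{k\geq0}$ is bounded. For any $\eta>0$, two of its terms, with indices $k<k'$, are $\eta$-close. Then $S^{k'-k-1}D^{l_{k'}-l_k}\in\cS_Z$ is $\eta$-close to $S^{-1}$. Hence $S^{-1}\in\cS_Z$.

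Fix a sequence $l\to+\infty$ along which the orthogonal part of $D^l$ tends to the identity. For $(S,q)\in\mathcal E$, we have
\[
D^lSD^{-l}(Z+D^lq)\subset Z.
\]
Passing to the limit gives $S\in\cS_Z$. Therefore $Z+q\subset S^{-1}Z=Z$. So $q$ belongs to
\[
\mathcal T=\{y\in Y:Z+y\subset Z\},
\]
which is closed, stable under addition, and invariant under $\cS_Z$.

Let $\rho<1$ be the ratio of $D$ on $Y_0$. Its ratio on $Y_i$ is $\rho^{c_i}$. For $y\in\mathcal T$ and $s\geq0$, the vectors $\lfloor s\rho^{-l}\rfloor D^ly\in\mathcal T$ thus converge to $sy_0$ along our sequence. It follows that $\mathcal T_0=\mathcal T\cap Y_0$ is a closed convex cone, which contains $q_0$ for every $(S,q)\in\mathcal E$. In particular, $\mathcal T_0$ has nonempty interior in $Y_0$.

If $\mathcal T_0=Y_0$, we are done. Otherwise the dual cone $\mathcal T_0^*\subset Y_0$ contains a nonzero vector. Both cones are preserved by the orthogonal parts of the elements of $\cS_Z$, and these generate a relatively compact group. Average a nonzero vector of $\mathcal T_0^*$ over the closure of this group. The result $v$ is a fixed vector in $\mathcal T_0^*$. It is nonzero, because an interior point of $\mathcal T_0$ has positive scalar product with every nonzero vector of $\mathcal T_0^*$.
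\end{proof}

\subsection{Crossing a wall}

\begin{lemma}\label{lem:wall}
Let $\Phi$ be saturated, and suppose that $\Lambda$ contains a $\Phi$-flat. Let $b_*$ be an interior point of $\cL$ with $\chi(b_*)\leq0$ for all $\chi\in\Phi^c$. Assume that the weights of $\Phi^c$ vanishing at $b_*$ are
\[
\chi_i=c_i\chi_0\quad(0\leq i\leq r),\qquad1=c_0<\dots<c_r,
\]
and that $\chi_0\circ\iota\neq\chi_0$. Then $\Phi'=\Phi\cup\{\chi_0\}$ is saturated. Moreover, either $\Lambda$ contains a $\Phi'$-flat, or $\Gamma$ has a positive vector.
\end{lemma}

\begin{proof}
Set
\[
\Psi=\Phi\cup\{\chi_0,\dots,\chi_r\},\qquad Y_i=V_{\chi_i},\qquad Y=Y_0\oplus\dots\oplus Y_r.
\]
Since $b_*$ is interior to $\cL$, every positive root $\alpha$ is positive at $b_*$. So any weight of the form $\chi_i+\alpha$ is positive at $b_*$, and belongs to $\Phi$. Hence $\Phi'$ and $\Psi$ are saturated, and $N$ acts trivially on $V_\Psi/V_\Phi$. We identify this quotient with $Y$. The group $M\exp\fb$ acts on $Y$ through the group $\cS$ of the previous subsection.

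\medskip
\noindent\emph{Step 1: a factorization.}
Put
\[
U^-=N^-\ltimes V_{\Psi^c},\qquad Q=P\ltimes V_\Psi,\qquad\cU=\{x\in G:L(x)\in N^-P\}.
\]
For $n\in N^-$ we have $V=V_{\Psi^c}\oplus nV_\Psi$. So each $x\in\cU$ factors uniquely as $x=up$ with $u\in U^-$ and $p\in Q$, and the factors are regular functions on the Zariski open set $\cU$. An element $p\in Q$ induces an affine map $\bar p$ of $Y$, characterized by
\[
p(y+V_\Phi)=\bar p(y)+V_\Phi.
\]
For $x=up$ as above, we write
\[
\bar p(y)=\ell(x)\bigl(y+q(x)\bigr),\qquad\ell(x)\in\GL(Y),\quad q(x)\in Y.
\]
Thus $\ell$ and $q$ are regular on $\cU$. The map $\ell(x)$ is induced by the $MA$-component of $L(x)$. It preserves each $Y_i$, and it lies in $\cS$ when $\zeta(x)\in\fb$.

\medskip
\noindent\emph{Step 2: two loxodromic elements.}
The weights in $\Psi^c$ are negative near $b_*$, and $\chi_0\neq0$ takes both signs near $b_*$. So there are loxodromic elements $\gamma_1,\gamma_2\in\Gamma$ whose Jordan projections $b_1,b_2$ satisfy
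\[
\chi_0(b_1)<0<\chi_0(b_2),\qquad\chi(b_1)<0\ \text{ and }\ \chi(b_2)<0\quad\text{for }\chi\in\Psi^c.
\]
Their linear parts are semisimple. Hence $\gamma_i$ is conjugate, by an element of $\ker\zeta$, to a map
\[
\sigma_i=T_{\tau_i}\circ m_ie^{b_i},\qquad m_i\in M,\quad m_ie^{b_i}\tau_i=\tau_i.
\]
No weight of $\Phi^c$ vanishes at $b_i$, so $\tau_i\in V_\Phi$. Therefore $\sigma_i\in Q$, and $D_i=\bar\sigma_i$ is a linear map belonging to $\cS$. The map $D_1$ is a contraction.

Conjugating $\Gamma$ and moving $\Lambda$ by an element of $G$ affects neither the hypotheses nor the conclusion. We may thus assume that
\[
\gamma_1=\sigma_1,\qquad\gamma_2=f\sigma_2f^{-1},\quad f\in\ker\zeta.
\]

Conjugation by $(m_ie^{b_i})^n$ contracts $U^-$ exponentially fast, whereas conjugation by $T_{n\tau_i}$ has norm $O(n)$. Consequently,
\begin{equation}\label{eq:contract}
\sigma_i^nu\sigma_i^{-n}\longrightarrow1\quad\text{in }G,\text{ uniformly for }u\text{ in compact subsets of }U^-.
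\end{equation}

Consider the closed set
\[
Z=\{z\in Y:z+V_\Phi\subset\Lambda\}.
\]
It satisfies $D_1Z=Z$. Let us check that $0\in Z$. By Zariski density, some $\Gamma$-translate of the given $\Phi$-flat has the form $xV_\Phi$ with $x=up\in\cU$. Then $\Lambda$ contains the flats
\[
\gamma_1^nxV_\Phi=(\sigma_1^nu\sigma_1^{-n})\bigl(D_1^n\bar p(0)+V_\Phi\bigr).
\]
By \eqref{eq:contract}, they converge to $V_\Phi$.

\medskip
\noindent\emph{Step 3: balanced words.}
Fix $g'\in\Gamma$ such that $x'=g'f\in\cU$. Choose sequences of integers $n,m\to+\infty$ such that $n\chi_0(b_1)+m\chi_0(b_2)$ stays bounded. Then $D_1^n\ell(x')D_2^m$ stays in a compact subset of $\cS$. After extraction, it converges to some $S_0\in\cS$. We claim that
\begin{equation}\label{eq:invariance}
S_0\,\ell(x)\bigl(Z+q(x)\bigr)\subset Z\qquad\text{for every }x\in\cU\cap f^{-1}\Gamma.
\end{equation}

Write $x=f^{-1}g=up$ with $g\in\Gamma$, and let $z\in Z$. The set $\Lambda$ contains
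\[
\gamma_1^ng'\gamma_2^mg\,(z+V_\Phi)=\sigma_1^n\,x'\,(\sigma_2^mu\sigma_2^{-m})\bigl(D_2^m\bar p(z)+V_\Phi\bigr).
\]
By \eqref{eq:contract}, the element $x_m'=x'\sigma_2^mu\sigma_2^{-m}$ tends to $x'$. For large $m$ it factors as $u_m'p_m'$, and both factors converge. The flat above is then equal to
\begin{equation}\label{eq:flat}
(\sigma_1^nu_m'\sigma_1^{-n})(y_{n,m}+V_\Phi),\qquad
y_{n,m}=D_1^n\ell(x_m')\bigl(D_2^m\bar p(z)+q(x_m')\bigr).
\end{equation}
The term $D_1^n\ell(x_m')q(x_m')$ tends to $0$. The maps $\ell(x_m')$ preserve each $Y_i$ and tend to $\ell(x')$, and conjugation by $D_1$ is an isometry on the space of maps preserving each $Y_i$. Hence $D_1^n\ell(x_m')D_2^m\to S_0$, and $y_{n,m}\to S_0\bar p(z)$. By \eqref{eq:contract} again, the flats \eqref{eq:flat} converge to $S_0\bar p(z)+V_\Phi$. This flat is therefore contained in $\Lambda$, which proves \eqref{eq:invariance}.

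\medskip
\noindent\emph{Step 4: the alternative.}
The set $\mathcal X=\cU\cap f^{-1}\Gamma$ is Zariski dense in $\cU$, and $\ell(x)\in\cS$ for $x\in\mathcal X$. The vectors $q(x)_0$ with $x\in\mathcal X$ span $Y_0$. Indeed, a linear form vanishing on them vanishes on $q(x)_0$ for all $x\in\cU$, and $q(T_y)=y$ for $y\in Y$.

We may thus apply Lemma \ref{lem:similarity} to $Z$, to $D_1$, and to the pairs $(S_0\ell(x),q(x))$ with $x\in\mathcal X$. If $Z+Y_0=Z$, then $Y_0\subset Z$, so $\Lambda$ contains the $\Phi'$-flat $V_\Phi\oplus Y_0$. Otherwise there is a nonzero $v\in Y_0$ such that
\begin{equation}\label{eq:positive}
\ell(x)v\in\R_{>0}\,S_0^{-1}v\quad\text{and}\quad\langle v,q(x)\rangle\geq0\qquad\text{for all }x\in\mathcal X.
\end{equation}

\medskip
\noindent\emph{Step 5: $v$ is a positive vector.}
By Zariski density, $\ell(x)v\in\R S_0^{-1}v$ for all $x\in\cU$. Taking $x=1$ shows that $S_0^{-1}v\in\R v$. Taking $x\in MA$ then shows that $MA$ preserves the line $\R v$. So $v$ is an eigenvector of $\fa$, whose weight restricts to $\chi_0$ on $\fb$. This gives condition (1) of Definition \ref{def:positive}.

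Let $\varepsilon:P\to\{\pm1\}$ be the sign of the eigenvalue of $P$ on $\R v\subset V_\Psi/V_\Phi$. It is a continuous character. By \eqref{eq:positive}, the value of $\varepsilon$ on the $P$-component of $L(x)$ is the same for all $x\in\mathcal X$.

Let $\delta\in\Gamma$ be loxodromic, and write $L(\delta)=hsh^{-1}$, where $s=m_\delta e^{\lambda(\delta)}$ and $m_\delta$ is an elliptic part. Choose $g_1,g_2\in\Gamma$ such that
\[
L(f^{-1}g_1)h=n_1p_1\in N^-P,\qquad h^{-1}L(g_2)=n_2p_2\in N^-P.
\]
Then
\[
L(f^{-1}g_1\delta^kg_2)=n_1p_1(s^kn_2s^{-k})\,s^kp_2,
\]
and $s^kn_2s^{-k}\to1$. For large $k$, this element therefore lies in $N^-P$, with $P$-component $\tilde p_ks^kp_2$, where $\tilde p_k\to p_1$. So $\varepsilon(p_1)\varepsilon(m_\delta)^k\varepsilon(p_2)$ is independent of $k$ for large $k$. Hence $\varepsilon(m_\delta)=1$, that is, $m_\delta v=v$. This is condition (2).

Finally, let $W$ be the span of the vectors $w$ with $T_w\in\Gamma$. It is $H$-invariant, so it is the sum of its intersections with the weight spaces. Fix $x=up\in\mathcal X$. For $w\in V$ we have $xT_w=uT_{L(p)w}p$. Splitting $L(p)w$ along $V_{\Psi^c}\oplus V_\Psi$ gives
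\[
q(xT_w)=q(x)+\kappa(w),\qquad\kappa(w)=\ell(x)^{-1}\operatorname{pr}_Y\bigl(L(p)w\bigr),
\]
where $\operatorname{pr}_Y$ is the orthogonal projection to $Y$. The map $\kappa$ is linear and $\kappa(W)=W\cap Y$. If $T_w\in\Gamma$, then $xT_{jw}\in\mathcal X$ for all $j\in\Z$, and \eqref{eq:positive} forces $\langle v,\kappa(w)\rangle=0$. So $v$ is orthogonal to $W\cap Y$, hence to $W$. This is condition (3).
\end{proof}

\subsection{Proof of Proposition \ref{prop:enlarge}}

Let $F$ be the second projection of $R=\lim\gr(\gamma_n)$. Write $L(\gamma_n)=k_ne^{a_n}k_n'$, with $k_n,k_n'\in K$ and $a_n=\mu(\gamma_n)$. After extraction, $k_n\to k$, the sequence $k_n'$ converges, and $\chi(a_n)$ converges in $[-\infty,+\infty]$ for each weight $\chi$. Since $\vec R$ is the limit of the graphs of the maps $L(\gamma_n)$, we obtain
\[
\vec F=kV_{\Phi_0},\qquad\Phi_0=\{\chi:\lim\chi(a_n)>-\infty\}.
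\]
Positive roots are nonnegative on $a_n$, so $\Phi_0$ is saturated and $F$ is a $\Phi_0$-flat. If $\Phi_0^c$ is empty, then $F=V$ and there is nothing to prove.

Otherwise, Fact \ref{fact:cone} gives a point of $\cL$ at which every weight of $\Phi_0^c$ is negative. After a perturbation, we get an interior point $b$ with this property. The point $\iota b$ is also interior. Choose an interior point $b'$ near $\iota b$ such that:
\begin{enumerate}
\item[(a)] $\chi(b')$ has the sign of $\chi(\iota b)$ whenever $\chi(\iota b)\neq0$;
\item[(b)] no two linearly independent weights of $\Phi_0^c$ vanish at the same point of the segment $[b,b']$.
\end{enumerate}
Condition (a) holds near $\iota b$. Condition (b) holds for $b'$ outside finitely many hyperplanes of $\fb$.

Let $\Phi\supset\Phi_0$ be maximal among the saturated sets for which $\Lambda$ contains a $\Phi$-flat. We claim that $\Phi$ contains every weight that is positive at $b'$. Suppose not. All weights of $\Phi^c$ are negative at $b$, so there is a first point $b_*$ of $[b,b']$ at which one of them vanishes, and $b_*\neq b'$. This point is interior to $\cL$, by convexity. By (b), the weights of $\Phi^c$ vanishing at $b_*$ are proportional. As they are all negative at $b$, they are positive multiples of the shortest one, $\chi_0$. We have $\chi_0(b)<0<\chi_0(b')$, so (a) implies $\chi_0\circ\iota\neq\chi_0$. Since $\Gamma$ has no positive vector, Lemma \ref{lem:wall} contradicts the maximality of $\Phi$. This proves the claim.

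For $\chi\in\Phi_0^c$, the weight $\chi\circ w_0$ takes the value $-\chi(b)>0$ at $\iota b$. By (a) and the claim, it belongs to $\Phi$. If $\dot w_0\in K$ represents $w_0$, it follows that $\dot w_0V_\Phi\supset V_{\Phi_0^c}$. Hence
\[
k\dot w_0V_\Phi+\vec F=V.
\]
Let $F'\subset\Lambda$ be a $\Phi$-flat. The set of $g\in G$ for which $gF'$ is transverse to $F$ is Zariski open, and we have just seen that it is nonempty. It therefore contains some $\gamma\in\Gamma$. The flat $\gamma F'\subset\Lambda$ is transverse to $F$.\qed

\section{Proof of the main theorems}\label{sec:theorems}

\subsection{Proof of Theorem \ref{thm:general}}

Parallel volume enters only through the following results of Goldman and Hirsch, quoted in this form in \cite[Section 2]{DGH1}. We write $\cd$ for cohomological dimension.

\begin{fact}[\cite{GH84,GH86}]\label{fact:GH}
Let $\Gamma\leq\SL_d(\R)\ltimes\R^d$ divide a domain. Then $\Gamma$ preserves no proper affine subspace. If $\Gamma$ is torsion-free, then $\cd\Gamma\geq d$.
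\end{fact}

We first check that $\Gamma$ is Zariski dense in $H\ltimes V$. The translations in the Zariski closure of $\Gamma$ form an $H$-invariant linear subspace $V'\subset V$. The quotient of the Zariski closure by $V'$ is reductive. Its affine action on $V/V'$ is thus a completely reducible linear action on $V/V'\oplus\R$, and so it has a fixed point. Hence $\Gamma$ preserves a flat of direction $V'$, and $V'=V$ by Fact \ref{fact:GH}.

Suppose now that $\Omega\neq V$, and let $F\subset\partial\Omega$ be the limit flat of Proposition \ref{prop:boundary}. By Proposition \ref{prop:enlarge}, the closed invariant set $\Lambda=V\setminus\Omega$ contains a flat transverse to $F$. This contradicts the choice of $F$.\qed

\subsection{Proof of Theorems \ref{thm:complex} and \ref{thm:dense}}

Replacing $\Gamma$ by a subgroup of finite index changes neither $\Omega$ nor $H$. In Theorems \ref{thm:simple} and \ref{thm:complex} we may therefore assume that $L(\Gamma)\leq H$. In Theorem \ref{thm:dense} this holds already. In each case it remains to exclude positive vectors.

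\begin{proof}[Proof of Theorem \ref{thm:complex}]
Take a Cartan decomposition with $\fp=i\fk$. Then $i\fa$ is contained in the Lie algebra of $M$. For $a\in\fa$, the element $ia$ multiplies a vector of weight $\chi$ by $i\chi(a)$. So $M^\circ$ fixes no nonzero vector of nonzero weight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Take $\fa$ diagonal, with the usual positive roots. A positive vector would be a multiple of a basis vector $e_j$. By condition (2) of Definition \ref{def:positive}, every loxodromic element of $L(\Gamma)$ would then have positive $j$-th eigenvalue. By hypothesis, this forces $j\in\{1,d\}$.

These two indices do not occur in our argument. The positive vector produced in the proof of Proposition \ref{prop:enlarge} has a weight that takes both signs on the interior of $\cL$, whereas the weights of $e_1$ and $e_d$ have constant sign on the open Weyl chamber. So the proof of Proposition \ref{prop:enlarge} applies to $\Gamma$, and we conclude as for Theorem \ref{thm:general}.
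\end{proof}

\subsection{Proof of Theorem \ref{thm:simple}}

If $\iota$ is the identity, there is no positive vector. This covers every case except those in which the restricted root system has type $A_n$ with $n\geq2$, type $D_n$ with $n$ odd, or type $E_6$. Let $\fh_1$ be the Lie algebra of the noncompact factor. By the classification of real simple Lie algebras \cite[Appendix C]{Kna}, and since the split forms are excluded, it remains to treat the cases where
\[
\fh_1\text{ is complex},\qquad\fh_1=\mathfrak{sl}_n(\HH)\ \ (n\geq3),\qquad\text{or}\qquad\fh_1=\mathfrak e_{6(-26)}.
\]
These algebras do have representations with $M^\circ$-fixed vectors of nonzero weight. We show that such representations are too large to occur.

Since $\Gamma$ is discrete and $V$ is a connected solvable normal subgroup of $H\ltimes V$, a theorem of Auslander \cite[Theorem 8.24]{Rag} shows that the closure of $L(\Gamma)$ in $H$ has solvable identity component. By Zariski density, the Lie algebra of this component is an ideal of the semisimple algebra $\fh$, so it is zero. Thus $L(\Gamma)$ is discrete. The group $\Gamma$ is finitely generated, so by Selberg's lemma we may assume that $L(\Gamma)$ is torsion-free.

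The translations in $\Gamma$ form a lattice in an $H$-invariant subspace $W$. By Fact \ref{fact:GH} and the subadditivity of cohomological dimension,
\[
d\leq\cd\Gamma\leq\dim W+\cd L(\Gamma)\leq\dim W+\dim H/K.
\]
So the $H$-invariant subspace $W^\perp$ has dimension at most $\dim H/K$.

A positive vector would lie in $W^\perp$. Complexify $W^\perp$ and project this vector to a suitable irreducible summand. We obtain an irreducible complex representation $E$ of $\fh_1$ with
\begin{equation}\label{eq:small}
\dim_\C E\leq\dim H/K,
\end{equation}
which contains a nonzero vector of nonzero restricted weight annihilated by the centralizer $\mathfrak m_1$ of $\fa$ in $\fk\cap\fh_1$. We rule this out in each case.

\smallskip
\noindent\emph{The algebra $\fh_1$ is complex.} Here $\dim H/K=\dim_\C\fh_1$, and $E=E'\otimes E''$ with $E'$ holomorphic and $E''$ antiholomorphic. A nontrivial representation of dimension $s$ embeds $\fh_1$ in $\mathfrak{sl}_s(\C)$, so that $s^2>\dim_\C\fh_1$. By \eqref{eq:small}, one of $E'$ and $E''$ is therefore trivial. The elements $ia\in\mathfrak m_1$, for $a\in\fa$, then act on a vector of weight $\chi$ by $\pm i\chi(a)$. They annihilate it only if $\chi=0$.

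\smallskip
\noindent\emph{The algebra $\fh_1$ is $\mathfrak{sl}_n(\HH)$.} Here $\dim H/K=\binom{2n}{2}-1$. The only nontrivial irreducible representations of $\mathfrak{sl}_{2n}(\C)$ of dimension less than $\binom{2n}2$ are $\C^{2n}$ and its dual. The algebra $\mathfrak m_1=\mathfrak{sp}(1)^n$ annihilates no nonzero vector in either of them.

\smallskip
\noindent\emph{The algebra $\fh_1$ is $\mathfrak e_{6(-26)}$.} Here $\dim H/K=26$, while every nontrivial representation has dimension at least $27$.

\smallskip
Hence $\Gamma$ has no positive vector, and Theorem \ref{thm:general} gives $\Omega=\R^d$.\qed

\end{document}
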